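\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\title{On trees and co-trees of 3-connected planar graphs:\\ a proof of Gr\"unbaum's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The co-tree of a spanning tree $T$ of a plane graph is the spanning tree of the dual graph formed by the duals of the edges outside $T$. Barnette proved that every 3-connected planar graph has a spanning tree with maximum degree at most three. Gr\"unbaum conjectured in 1970 that this tree can be chosen so that its co-tree has maximum degree at most three as well. The best published bound for the two trees is four. We prove the conjecture. It is deduced from a theorem on hexagonal fragments of the vertex--face incidence graph, in which the degrees of the six attachment vertices are restricted individually.
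\end{abstract}

\section{Introduction} \label{sec:intro}

By a theorem of Tutte~\cite{Tutte} from 1956, 4-connected planar graphs are hamiltonian. A 3-connected planar graph need not even have a Hamilton path, which has led to the study of weaker spanning structures. A \emph{$k$-tree} is a spanning tree in which no degree exceeds $k$. Barnette~\cite{Barnette} found a 3-tree in every 3-connected planar graph in 1966, and Gao and Richter~\cite{GR} later found a closed spanning walk that visits no vertex more than twice.

Barnette's theorem applies both to a 3-connected plane graph $G$ and to its dual $G^*$. Every spanning tree $T$ of $G$ determines a spanning tree of $G^*$, its \emph{co-tree}, which consists of the duals of the edges not in $T$. Gr\"unbaum proposed that a single choice of $T$ can serve both graphs.

\begin{conjecture}[{\cite[p.~1148]{Grunbaum}}] \label{conj}
Every 3-connected planar graph has a 3-tree whose co-tree is a 3-tree.
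\end{conjecture}

Using canonical orderings, Biedl~\cite{Biedl} obtained a 5-tree whose co-tree is a 5-tree. Ortlieb and Schmidt lowered this bound by means of minimal Schnyder woods.

\begin{theorem}[{\cite{OS}}]
Every $3$-connected planar graph has a $4$-tree whose co-tree is a $4$-tree.
\end{theorem}

Ortlieb bounded the number of vertices of degree four in such a pair~\cite{Ortlieb2}, and showed that 4-connected planar graphs have a 3-tree whose co-tree is a 4-tree~\cite{Ortlieb1}.

Our aim is to prove Conjecture~\ref{conj} (Theorem~\ref{thm:main}). How little room it leaves can be seen by the method of \v{S}pacapan~\cite{Spacapan} and Lo~\cite{Lo}. They string fragments together between two vertices of large degree, and record how much degree each fragment needs at its endvertices. Since the two large vertices can help only a few fragments, the others have to share their endvertices exactly. The same happens for trees and co-trees when one of the large vertices is replaced by a face. Take a cycle $x_1 \dots x_n$ bounding a face, a vertex $t$, and vertices $z_i$ adjacent to $x_i$, $x_{i+1}$ and $t$. If $T$ and its co-tree are 3-trees, then $T$ contains at least $n-3$ edges of the cycle and joins at least $n-3$ of the $z_i$ to it, so all but at most nine of the $x_i$ have degree three in $T$. Our existence proof involves similar bookkeeping. We identify allowances of degree at the attachment vertices that suffice for every fragment (Theorem~\ref{thm:fragment}), and we pass single units of degree along linked fragments until each has such an allowance. No result of~\cite{Spacapan,Lo} is needed.

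Several ingredients are borrowed. The token systems defined below are a form of the orientations that encode Schnyder woods~\cite{Felsner} and of the tri-orientations of Fusy, Poulalhon and Schaeffer~\cite{FPS}, and Lemma~\ref{lem:normal} uses the familiar minimal orientation. The arcs from which we start correspond to the bidirected edges from which Ortlieb and Schmidt~\cite{OS} start. Fixing only part of the two trees and completing them at the end is an idea of Biedl~\cite{Biedl}.

We now fix some terminology. A \emph{patch} is a simple plane graph whose outer face is bounded by a chordless 6-cycle and whose other faces are bounded by 4-cycles. By a face of a patch we mean a bounded face. The vertices of the 6-cycle are \emph{outer} and the others are \emph{internal}. A patch is bipartite, and we call its two vertex classes \emph{colours}. A \emph{diagonal} of a face is a new edge drawn in it between two opposite vertices. A \emph{selection} is a set of diagonals, at most one in each face; faces without a diagonal are \emph{free}. The \emph{load} of a vertex is the number of selected diagonals at it plus the number of free faces at it.

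A \emph{token} is an incident pair of a vertex and a face. A \emph{token system} is a set of tokens in which every face and every internal vertex occurs exactly three times. We write $f=[a,b,c,d]$ if $a,b,c,d$ are the vertices of $f$ in counterclockwise order and $f$ has no token at $d$. We call $a$, $b$, $c$, $d$ the \emph{tail}, \emph{spare}, \emph{head} and \emph{apex} of $f$. The \emph{arc} of $f$ is the diagonal directed from $a$ to $c$. It has the spare on its right and the apex on its left.

\section{Results} \label{sec:results}

Consider a patch with a token system. Choose a direction for its outer cycle, and call the three outer vertices of one colour \emph{corners}. For a corner $x$, let $x^-$ and $x^+$ be its predecessor and successor on the outer cycle; the edge $x^-x$ is the \emph{door} of $x$. We speak of a \emph{fragment} if the tokens at outer vertices are exactly the following six distinct tokens: for each corner $x$,
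\begin{itemize}
\item a token at $x$ in the face on the edge $xx^+$, and
\item a token in the face on the door of $x$, either at $x^-$ or at $x$.
\end{itemize}
The corner $x$ is \emph{open} if the second token is at $x^-$, and \emph{closed} otherwise. The outer vertices other than the closed corners are the \emph{roots}.

We shall prove the following two theorems.

\begin{theorem} \label{thm:fragment}
Let $H$ be a fragment with at least one open corner. If all three corners are open, assume that $H$ has more than three faces. Then $H$ has a selection which is a forest, in which no two roots are connected, and in which the load of every vertex is at most its number of tokens.
\end{theorem}

\begin{theorem} \label{thm:main}
Every $3$-connected planar graph has a $3$-tree whose co-tree is a $3$-tree.
\end{theorem}

In Theorem~\ref{thm:fragment}, the vertex $x^-$ has load zero whenever $x$ is closed. The diagonals around $x^-$ then connect $x$ to the preceding corner. Hence every closed corner is connected to exactly one open corner.

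Section~\ref{sec:pre} shows that the arcs of a suitable token system nearly form the required forest, the obstacles being smaller fragments whose corners are all closed. It also describes how to open these corners. Theorem~\ref{thm:fragment} is then proved by induction in Section~\ref{sec:fragment}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}.

\subsection{Preliminaries} \label{sec:pre}

Let $H$ be as in Theorem~\ref{thm:fragment}. After a reflection we may assume that its outer cycle is directed counterclockwise.

\begin{lemma} \label{lem:count}
In any token system, a directed cycle $Z$ of arcs runs clockwise, and its vertices have exactly $|Z|-3$ tokens in the faces lying entirely inside $Z$.
\end{lemma}
\begin{proof}
Let $n$ vertices lie strictly inside $Z$ and $m$ faces entirely inside $Z$, and let $t$ be the number of tokens in question. The disc bounded by $Z$ is divided into $m$ quadrangles and $|Z|$ triangles, so $n=m+1$ by Euler's formula. Counting the tokens of the $n$ vertices gives $3n=3m-t+s$, where $s=|Z|$ if $Z$ runs clockwise and $s=0$ otherwise. Thus $s=t+3>0$.
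\end{proof}

\begin{lemma} \label{lem:normal}
The tokens at the internal vertices of $H$ can be rearranged so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item If the tail of a face is an outer vertex, then it is a closed corner and the face lies on its door.
\item If $[a,b,c,d]$ is a face and $a$ is internal, then the other face on $ad$ has a token at $a$.
\item No vertex is the tail of three faces.
\end{enumerate}
\end{lemma}
\begin{proof}
The token of a closed corner at its door is at the tail of its face. Every other token at an outer vertex $v$ lies in a face in which the counterclockwise edge leaving $v$ is an outer edge. If $[a,b,c,d]$ violated~(a), then $ab$, $bc$ and $cd$ would in turn be outer edges, and $ad$ would be a chord. So~(a) always holds.

Form a plane digraph on the faces and the internal vertices, in which an incident pair $v,f$ is directed from $v$ to $f$ if it is a token and from $f$ to $v$ otherwise. Reversing a directed cycle gives another token system with the same tokens at outer vertices. In a fixed polygonal drawing, reversing a counterclockwise cycle decreases the sum of $\int x\,dy$ over all directed edges. We may therefore assume that there is no counterclockwise directed cycle.

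Suppose $f=[a,b,c,d]$ violates~(b). The other face $f'$ on $ad$ has apex $a$ and tail $d$, and $d$ is internal by~(a). Then $f\,d\,f'\,a$ is a counterclockwise cycle, a contradiction.

Suppose $a$ is the tail of three faces. By~(b) these are all the faces at $a$, and the apex of each is the spare of the next. If the three spares are internal, they form a counterclockwise cycle with the three faces. If the spare $b$ of one face $[a,b,c,d]$ is outer, then $bc$ and $cd$ are outer edges, and $d$ is the next spare. Repeating this, we see that $H$ has three faces and that all its outer vertices have tokens. This case was excluded.
\end{proof}

\paragraph{States.}
We shall move tokens, without changing the number of tokens at any vertex, and collect faces into boxes. A \emph{box} is the part of $H$ bounded by a 6-cycle, provided that it is a fragment when this cycle is directed \emph{clockwise} and that its corners are internal vertices of $H$. The colour of a box is that of its corners. From now on a corner is a corner of a specified box unless we say otherwise.

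Given boxes without common faces, we call the remaining faces \emph{loose}. The \emph{cells} are the boxes and the loose faces. A token system together with such boxes is a \emph{state} if the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item For every corner $x$, the cell $h(x)$ on the other side of $xx^+$ has a token at $x$ and is not a box of the other colour. No closed corner is the tail of a loose face.
\item If $[a,b,c,d]$ is loose and $a$ is internal, then the other cell on $ad$, called the \emph{support} of the face, has a token at $a$. No vertex is the tail of three loose faces.
\item All faces at an outer vertex without tokens are loose, and loose faces satisfy Lemma~\ref{lem:normal}(a).
\end{enumerate}
Lemma~\ref{lem:normal} provides an \emph{initial state}, which has no boxes.

A loose face is \emph{slack} if its support is a loose face with the same tail, and \emph{taut} otherwise. The support of a slack face is taut, and its spare is the apex of the slack face. Every vertex is the tail of at most one taut face, since two such faces and their supports would have four tokens at it. A \emph{ring} is a directed cycle of arcs of taut faces.

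\begin{lemma} \label{lem:ring}
The faces on and inside a ring $Z$ form a box whose corners are closed and lie on $Z$. Adding this box and discarding the boxes inside $Z$ gives a state, in which every loose face is taut or slack as it was before.
\end{lemma}
\begin{proof}
The faces at an outer vertex without tokens are taut, and their arcs lead from a closed corner of $H$ to the preceding corner of $H$. Following taut faces from one of them, we reach an open corner of $H$ and stop. Hence $Z$ uses no such face and no outer vertex.

A vertex $x$ of $Z$ has tokens in the two faces of $Z$ at $x$, and one further token. If these faces have the same apex, they share an edge outside $Z$, and the further token is inside $Z$. Otherwise it is outside $Z$, in the support of the face with tail $x$. By Lemma~\ref{lem:count}, the apex changes at exactly three vertices of $Z$. These vertices and the three apices form a 6-cycle enclosing precisely the faces on and inside $Z$. The only enclosed faces at one of these apices are the faces of $Z$ with that apex. So there is no chord inside the 6-cycle, the apices have no tokens inside it, and we have a box with three closed corners.

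For a new corner $x$, the cell $h(x)$ was the support of a taut face, so it has a token at $x$ and is not a loose face with tail $x$. If it were a box of the other colour, then~(S1) for its corner $x^+$ would give $x^+$ a token in a face with apex $x^+$. If the cell $h(y)$ of a surviving corner $y$ is merged into the new box, then $y$ has a token in that box and is one of its corners. This proves~(S1), and (S2) and~(S3) are clear. Finally, if the support of a slack face is merged into the box, then their common edge is inside $Z$, and so is the slack face.
\end{proof}

We call this operation \emph{boxing} $Z$. Two boxes with a common edge lie on the same side of $Z$, so they survive or are discarded together.

Let $x$ be a closed corner of a box $B$, and let $g$ be the cell on the other side of its door. The only token of $x$ outside $B$ lies in $h(x)$. By~(S1), $x$ is of one of the following types.
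\begin{enumerate}[label=(T\arabic*)]
\item $g=h(x)$ is a loose face $[x^-,x,x^+,z]$, called the \emph{ear} at $x$.
\item $g=h(x)$ is a loose face $[z,x^-,x,x^+]$.
\item $g$ is a loose face $[a,b,x^-,x]$.
\item $g$ is a box of the other colour, in which $x^-$ is a closed corner with the same door.
\item $g=h(x)$ is a box of the same colour, in which $x$ is an open corner. We call $x$ a \emph{joint}.
\end{enumerate}
If $x$ lies on any other box of the colour of $B$, then~(S1), applied to both boxes, shows that $x$ is a joint. Corners of types (T2), (T3) and~(T4) can be \emph{opened} as follows.
\begin{itemize}
\item For~(T2), add $g$ to $B$. The open corner $z$ takes the place of $x$, and $g$ is called a \emph{collar}.
\item For~(T3) and~(T4), consider the two faces on the door. In the one inside $B$ move the token from $x$ to $x^-$, and in the other move the token from $x^-$ to $x$.
\end{itemize}
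For~(T3), the face $g$ becomes $[x,a,b,x^-]$. For~(T4), both $x$ and $x^-$ become open; we call them \emph{private} corners and \emph{partners} of each other.

\begin{lemma} \label{lem:open}
Opening a corner gives a state. A loose face other than $g$ changes between taut and slack only if it is a slack face supported by $g$, and then it becomes taut.
\end{lemma}
\begin{proof}
For~(T3) and~(T4), the only cell that loses its last token at some vertex is the face $g$ in~(T3), at $x^-$. Conditions (S1) and~(S2) could require this token only on behalf of the cell across the door. That cell is $B$, and $x^-$ is not a corner of $B$. The new face $[x,a,b,x^-]$ is supported by $B$ and is the only loose face with tail $x$.

For~(T2), the vertex $z$ is internal by~(S3), because $B$ contains a face at $x^+$. It is not already a corner of $B$, for then $x^-$ or $x^+$ would be surrounded by $B$ and $g$ and have at most one token. So $B\cup g$ is a box. The cell $h(z)$ is the former support of $g$. As in Lemma~\ref{lem:ring}, it is not a box of the other colour. If $h(y)=g$ for a corner $y$ of another box, then $y=z$, since the edges following $x^-$ and $x$ on $g$ belong to $B$. Thus~(S1) holds. The remaining assertions are immediate.
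\end{proof}

A vertex becomes the tail of a loose face only when it is opened as a corner of type~(T3), and only such tails become corners. Therefore a private corner is never the tail of a loose face and never a joint. For the same reason, at a joint the box in which it is open is older than the box in which it is closed.

\paragraph{Clusters and histories.}
Some joints will be declared to be \emph{links}. The older box at a link is the \emph{parent} and the younger is the \emph{child}. The \emph{link graph} is the multigraph whose vertices are the boxes and whose edges are the links. Its components are the \emph{clusters}, which we also regard as regions of the plane. The boundaries of the boxes of a cluster $K$ form a 2-connected plane graph. Its faces other than these boxes are the \emph{gaps} of $K$, and each gap is bounded by a cycle.

An \emph{exit} is an open corner that is neither private nor a link. Define a digraph $D$ on the vertices of $H$ and the clusters. It consists of the arcs of the taut faces, an arc from each closed corner that is not a link to its cluster, and an arc from each cluster to each of its exits. Every vertex of $H$ has outdegree at most one in $D$.

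A cluster is \emph{stuck} if all its open corners are links and some corner on its unbounded gap is not of type~(T1). A \emph{defect} is a stuck cluster or a directed cycle of $D$. The corners at which such a cycle enters clusters are its \emph{entries}.

Some open corners will be \emph{marked}, and a cluster is marked if it has a marked corner. A \emph{history} is a sequence of the following moves, starting from the initial state.
\begin{enumerate}[label=(M\arabic*)]
\item Box a ring.
\item Turn a joint that is not yet a link into a link.
\item Open a corner of type~(T4), or a corner of type (T2) or~(T3) whose cluster is marked or has no exit.
\item Take a directed cycle of $D$ that is not a ring, whose clusters are unmarked and whose entries are of type (T2) or~(T3). Draw it as a simple closed directed curve $Y$, called a \emph{barrier}, which follows a path of the link graph in each cluster and crosses each box of that path from corner to corner. If some entry is followed on its box by a private corner, choose such an entry and call $Y$ \emph{special}; otherwise choose any entry. Open the chosen entry and mark the resulting open corner.
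\end{enumerate}
An unmarked cluster always has at most one exit, since linking two clusters uses up an exit. Each boxing reduces the number of loose faces, and each box takes part in at most three openings and three links. So the length of a history is bounded in terms of $H$.

We want a history that removes all defects without destroying the barriers. A barrier $Y$ \emph{meets} a cell if it passes through its interior, and the colour of $Y$ is that of the vertices of its cycle. Let $R(Y)$ be the closed region on the right of $Y$. If $Y$ enters a box at a corner $x$, then $x^-$ is on its right and $x^+$ on its left. If it leaves at $x$, the sides are reversed.

A loose face or a cluster is \emph{$Y$-inner} if its interior intersects $R(Y)$. A defect is $Y$-inner if all its faces and clusters are. A move is \emph{$Y$-confined} if the ring in~(M1), the clusters in~(M2) or the cycle in~(M4) are $Y$-inner, and if every corner it opens has its door in $R(Y)$. The move that draws $Y$ is $Y$-confined.

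\begin{lemma} \label{lem:confined}
Suppose that all moves since $Y$ was drawn are $Y$-confined. If a ring enclosing the left side of $Y$ has been boxed, then $Y$ lies in one box, all loose faces and clusters are $Y$-inner, and all doors lie in $R(Y)$. Otherwise the following hold.
\begin{enumerate}[label=(\alph*)]
\item $Y$ runs only along arcs of taut faces and through boxes of its own colour. It touches the boundary of a cell only at vertices, and it enters or leaves the cell only where the cell has a token.
\item The loose faces and clusters that are not $Y$-inner are unchanged, and so is their being taut or stuck. Every arc of $D$ that has been created or deleted starts at a vertex in $R(Y)$ or at a $Y$-inner cluster.
\item A directed cycle of $D$ containing a $Y$-inner face or cluster is $Y$-inner.
\item If a closed corner $x$ is the head of a $Y$-inner taut face, then its door lies in $R(Y)$.
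\end{enumerate}
\end{lemma}
\begin{proof}
A $Y$-inner ring encloses either all of the left side of $Y$ or none of it. The first case is clear. In the second, boxing affects only $Y$-inner faces and clusters and preserves~(a).

Consider an opening with its door in $R(Y)$. The cells on both sides of the door intersect $R(Y)$ in their interiors. For~(T3), $Y$ does not meet $g$, as otherwise the apex $x$ would be on its left. For both (T2) and~(T3), the edge from the tail to the spare of $g$ lies in $R(Y)$, so a face that becomes taut is $Y$-inner. Finally, if the ear at a corner is $Y$-inner, then so is the cluster of that corner. This proves~(a) and~(b).

When $Y$ was drawn, each cluster on its cycle had a single exit, which lay on $Y$. Hence the exits of all $Y$-inner clusters lay in $R(Y)$, and confined moves preserve this. The heads of $Y$-inner faces also lie in $R(Y)$. Suppose a vertex of $R(Y)$ has an outgoing arc that belongs to a face, or leads to a cluster, that is not $Y$-inner. By~(b) this arc was present when $Y$ was drawn. The vertex lies on $Y$, so its only outgoing arc at that time belonged to the cycle of $Y$, a contradiction. This proves~(c).

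In~(d) the face is $h(x)=[a,b,x,x^+]$, and the edge $xb$ lies in $R(Y)$. Turning around $x$ from $xb$ to the door, we pass only cells without a token at $x$. By~(a) we do not cross $Y$.
\end{proof}

A barrier $Y$ is \emph{spent} if it lies in one cluster and changes boxes only at links. A spent barrier stays spent. It is \emph{intact} if Lemma~\ref{lem:confined}(a) holds and every corner opened since $Y$ was drawn, in a box met by $Y$, had its door in $R(Y)$.

\begin{lemma} \label{lem:history}
Some history ends in a state without defects in which every barrier is spent or intact.
\end{lemma}
\begin{proof}
Let $\mathcal Y=(Y_1,\dots,Y_k)$ with $k\ge0$. A \emph{$\mathcal Y$-history} is a history that draws these barriers in this order, in which every move from the drawing of $Y_j$ onwards is $Y_j$-confined for each $j$, and at whose end all other barriers are spent. We say \emph{inner} and \emph{confined} for $Y_j$-inner and $Y_j$-confined for all $j$. We show that every $\mathcal Y$-history can be continued by confined moves so that one of the following holds.
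\begin{enumerate}[label=(\Roman*)]
\item No defect is inner, and each barrier drawn in the continuation is spent or intact.
\item $k\ge1$, the continued history is a $\mathcal Y$-history, and $Y_k$ is spent.
\end{enumerate}
The lemma is the case of the empty history with $k=0$. We use downward induction on the length of the given history. Let $\sigma$ be a longest $\mathcal Y$-history continuing it, and assume that $\sigma$ does not satisfy~(II). At the end of $\sigma$ there is no inner ring, and every joint between inner clusters is a link. Moreover, a loose face or cluster met by $Y_i$ is $Y_j$-inner for all $j\le i$.

\medskip\noindent\textbf{Claim.} \emph{No inner cluster is stuck at the end of $\sigma$.}

\smallskip
Suppose $K$ is one. If $k=0$, let $\varphi$ be its unbounded gap. If $k\ge1$, then $Y_k$ meets a cell outside $K$, because it is not spent and every corner common to two boxes of $K$ is a link. Let $\varphi$ be the gap containing that cell. In both cases, $\varphi$ and the interior of $K$ are connected sets that intersect every $R(Y_j)$.

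If $Y_i$ intersects both of these sets, then it passes from $K$ into $\varphi$ at a closed corner $x$. Since $x$ is not the tail of a loose face, Lemma~\ref{lem:confined}(a) shows that $x$ is a joint. Its other box lies in a cluster met by $Y_i$.

Suppose there is a joint on the boundary of $\varphi$. It is not a link, so the cluster of its other box is not $Y_i$-inner for some $i$. Choose the joint and $i$ so that $i$ is largest. The two edges at the joint are on the left of $Y_i$, so $Y_i$ intersects both $\varphi$ and the interior of $K$. The previous paragraph gives a joint on the boundary of $\varphi$ whose other cluster is $Y_j$-inner for all $j\le i$. That cluster is not inner, which contradicts the choice of $i$.

So there is no such joint, and no $Y_j$ intersects both sets. For each $j$ one of the two sets is therefore contained in $R(Y_j)$, and hence so is the boundary of $\varphi$. A corner of type (T2), (T3) or~(T4) on this boundary could be opened by a confined move~(M3). Thus all its corners are of type~(T1). The arcs of their ears form a directed cycle with $K$ on its right. It runs clockwise by Lemma~\ref{lem:count}, so $\varphi$ is unbounded. Then $K$ is not stuck, and the claim follows.

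\medskip
Now consider an inner directed cycle of $D$. None of its entries is a joint, so each is the head of an inner taut face and is of type (T2), (T3) or~(T4). By Lemma~\ref{lem:confined}, opening it would be a confined move. Since $\sigma$ is longest, no entry is of type~(T4) and the clusters on the cycle are unmarked. Hence every node on an inner cycle has outdegree one, and the inner cycles are pairwise disjoint. If there is none, (I) holds.

Draw the inner cycles as disjoint curves, as in~(M4). Choose a curve $Z_1$ with $R(Z_1)$ maximal under inclusion, then a curve $Z_2$ with $R(Z_2)$ maximal among those not lying in $R(Z_1)$, and so on, until every curve lies in some $R(Z_i)$. By maximality, the regions $R(Z_1),\dots,R(Z_r)$ are pairwise disjoint. No loose face or cluster is $Z_i$-inner for two values of $i$, as it would be met by two of the curves.

For each $i$ separately, continue $\sigma$ by the move~(M4) that draws $Z_i$, and apply the induction hypothesis to $(Y_1,\dots,Y_k,Z_i)$. Outcome~(II) would give a $\mathcal Y$-history longer than $\sigma$. So we obtain a continuation $\sigma_i$ of $\sigma$, by moves that are confined and $Z_i$-confined, after which no inner defect is $Z_i$-inner. Its barriers are spent or intact; for $Z_i$ this follows from Lemma~\ref{lem:confined}.

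We now perform $\sigma_1,\dots,\sigma_r$ one after another. At most one $R(Z_i)$ is unbounded, and we put that continuation last. Whether a move of $\sigma_i$ is available depends only on $Z_i$-inner faces and clusters. Indeed, a $Z_i$-inner slack face has a $Z_i$-inner support, and a taut face cannot become slack. By Lemma~\ref{lem:confined}(b), $\sigma_i$ changes no other faces or clusters. The one exception is that the last continuation may enclose all of them in a single box, and then the barriers of the other continuations become spent. So we obtain a history whose new barriers are spent or intact.

Consider an inner defect of the resulting state. If it involves a $Z_i$-inner face or cluster, then by Lemma~\ref{lem:confined} it is $Z_i$-inner and was a defect at the end of $\sigma_i$. Otherwise it was a defect at the end of $\sigma$ and lies in no $R(Z_i)$. Both are impossible, so~(I) holds.
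\end{proof}

\subsection{Proof of Theorem~\ref{thm:fragment}} \label{sec:fragment}

We use induction on the number of faces. Fix a state given by Lemma~\ref{lem:history}; in particular, $D$ is acyclic.

The \emph{core} of a box is the box as it was created, with the tokens it had then. A box consists of its core and its collars, and we identify the three corners of the box with the corresponding corners of the core. A core has fewer faces than $H$, and all its corners are closed. Let $O$ be a nonempty set of its corners and let $\varepsilon\in\{-,+\}$. For each $x\in O$, move the token of $x$ in the face on $xx^\varepsilon$ to $x^\varepsilon$. The result is a fragment whose set of open corners is $O$, directed clockwise if $\varepsilon=-$ and counterclockwise if $\varepsilon=+$.

We shall assign a pair $(O,\varepsilon)$ to each box. The \emph{allowance} of the box is then one token at $x$ and one at $x^\varepsilon$ for each $x\in O$, and two tokens at each other corner. The present tokens provide the allowances in which $O$ is the set of open corners and $\varepsilon=-$, but some of these sets may be empty.

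\medskip\noindent\textbf{Step 1: every cluster gets an open corner that is not a link.}
Suppose a cluster $K$ has none. Since it is not stuck, all corners on its unbounded gap have ears. These ears do not form a ring, so one of them, say $[x^-,x,x^+,z]$, is slack. We select its diagonal $xz$, paying with its token at $x$ and with the spare token of its support, which is at $z$. Its token at $x^-$ is given to the box. We now regard $x$ as an exit, and replace the arc $x\to K$ of $D$ by $K\to x\to z$.

After this has been done for all such clusters, $D$ is still acyclic. Indeed, a cycle through $x\to z$ would have to arrive from the unbounded gap of $K$ at a corner $y$ on that gap. But the only token of $y$ outside $K$ is the spare token of its ear, and this ear supports no slack face, since the edge $y^-y$ lies on a box. So no arc arrives there. Unmarked clusters still have at most one exit.

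\medskip\noindent\textbf{Step 2: every box gets a nonempty set $O$.}
An open corner that is not a link will always belong to the set $O$ of its box, and a closed corner that is not a link never will. A link will belong to the set $O$ of exactly one of its two boxes, its \emph{holder}.

Let $L_0$ consist of the boxes having an open corner that is not a link, together with their ancestors. For $i\ge1$, let $L_i$ consist of the boxes in no earlier layer that are descendants (for odd $i$) or ancestors (for even $i$) of a box in $L_{i-1}$. The union $L_0\cup\dots\cup L_i$ is closed under taking parents if $i$ is even, and under taking children if $i$ is odd. By Step~1 the layers cover all boxes.

A link between different layers is held by the box in the later layer. Within an even layer it is held by the parent, and within an odd layer by the child. Then no set $O$ is empty. Boxes in even layers hold links only to children, and they get $\varepsilon=-$. Boxes in odd layers have only links to parents in $O$, and they get $\varepsilon=+$. At a link $x$, the vertex $x^-$ of one box is the vertex $x^+$ of the other. So giving a link to the child does not change the total allowance at any vertex. We also note:
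\begin{equation} \label{eq:acyclic}
\text{directing each link away from its holder gives an acyclic orientation of the link graph.}
\end{equation}

\medskip\noindent\textbf{Step 3: full boxes.}
A box is \emph{full} if $|O|=3$. Its allowance is then one token at each of its six boundary vertices, for either sign. A full box can therefore \emph{hand over} any of its links to the other box at that link. The receiver keeps its sign, the full box takes the opposite sign, and the total allowance at each vertex is unchanged.

The induction hypothesis does not cover a full box whose core has three faces. In such a box we shall have to connect $x^-$ to $x^+$ for one corner $x$ of our choice. We call an auxiliary edge $x^-x^+$, drawn inside the box, the \emph{crossbar at $x$}. We now hand over links so that every remaining full box has a suitable crossbar. In each cluster we choose a box as its \emph{anchor}.

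\smallskip\noindent\textbf{Case I.} The cluster has a cycle in the link graph. Let the anchor be a box on such a cycle. While some full box has no crossbar, do the following. If one of its links lies on a cycle of the current link graph, put a crossbar at this link and delete the link from the link graph. If this is the first crossbar of the cluster, the box becomes the anchor. If instead all links of the box are bridges, then it is not the anchor, and it hands over the link leading towards the anchor.

\smallskip\noindent\textbf{Case II.} The cluster is a tree and is marked. Choose a marked corner $x$, and let its box be the anchor. The barrier of $x$ is not spent, since it would give a cycle in the link graph. So it is intact.

\smallskip\noindent\textbf{Case III.} The cluster is a tree and is unmarked. It has at most one exit, and it is a single box or has two leaves. Hence some box has two corners that are neither links nor exits. Let this box be the anchor, and let $x$ be the one of the two corners that is followed by the other. If the anchor is full, both are private.

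\smallskip
In Cases II and~III, every full box other than the anchor hands over the link leading towards the anchor, until no such box remains. If the anchor is then full, it gets the crossbar at $x$. In all cases the process stops, because links are handed only across bridges towards the anchor. Every full box now has exactly one crossbar.

\medskip\noindent\textbf{Step 4: the selection.}
Besides the diagonals of Step~1, select the arcs of all taut faces and of all collars. Each is paid for by the tokens at its two ends. Leave the other slack faces free. Each is paid for by its three tokens and by the spare token of its support, which is at its apex.

If the core of a full box has three faces, they surround one vertex $v$. Let the crossbar be at $x$. Select $vx^-$ and $vx^+$, and leave the third face free. In every other core, take the selection given by the induction hypothesis for $(O,\varepsilon)$. Every box stays within its allowance. A core corner covered by a collar has load at most two in the core and one in the collar. So the load of each vertex of $H$ is at most its number of tokens.

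To describe the connections in this selection, define a graph $S$. It consists of the arcs of the taut faces, the arcs $x\to z$ of Step~1, the crossbars, and \emph{box arcs}: in each box, an arc from each corner outside $O$ to the corner of $O$ to which it is connected in the core. Inside each box the selection is a forest, and it connects two boundary vertices only if the edges of $S$ in that box do. It therefore suffices to show that $S$ is a forest in which no two roots of $H$ are connected.

\medskip\noindent\textbf{Step 5: the directed part of $S$.}
Call a crossbar \emph{directed} if it comes from Case~III, or from Case~II with a special barrier. If it is at $x$, then the corner following $x$ is private and has partner $x^+$. We direct the crossbar from $x^+$ to $x^-$. Let $S_0$ be obtained from $S$ by deleting the undirected crossbars. A private corner has one partner, belongs to $O$ and is not a tail. So every vertex has outdegree at most one in $S_0$, and the roots of $H$ have outdegree zero by~(S3). Suppose that $S_0$ has a directed cycle $C$.

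First let $C$ contain no crossbar. As $D$ is acyclic, $C$ consists of box arcs between links of one cluster. Full boxes have no box arcs, so $C$ gives a closed trail in the link graph that avoids the links deleted in Step~3. It then also avoids the links that were handed over, as these are bridges. This contradicts~\eqref{eq:acyclic}.

A crossbar at $x$ from Case~III ends at the partner of the private corner $x$. This vertex has outdegree zero, because the box has only one crossbar. So $C$ contains no such crossbar.

Hence $C$ contains a crossbar from Case~II, with an intact barrier $Y$. It leads from the left of $Y$ to the right. The colours of $C$ and $Y$ differ, so by Lemma~\ref{lem:confined}(a), $C$ can return to the left only along a crossbar in a box met by $Y$. This crossbar is also from Case~II, say at the marked corner $y$, and $y^-$ is on the left of $Y$. The clusters met by $Y$ were unmarked when $Y$ was drawn, so $y$ was opened later. As $Y$ is intact, $y^-$ lies in $R(Y)$, a contradiction.

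Thus $S_0$ is a forest, and each of its components has exactly one vertex of outdegree zero. In particular, it connects no two roots.

\medskip\noindent\textbf{Step 6: the undirected crossbars.}
Suppose $S$ contains a cycle or a path between two roots. In the latter case close the path through the outer face of $H$. We obtain a closed curve $C$, which contains an undirected crossbar by Step~5.

Suppose $C$ contains a crossbar from Case~I. The deletions in Step~3 did not disconnect the cluster, so the link of this crossbar lies on a cycle of the original link graph containing no other deleted link. This cycle can be drawn through its boxes and links so that it crosses the crossbar once and is otherwise disjoint from $C$. That is impossible.

So all undirected crossbars of $C$ come from Case~II. Choose the one whose barrier $Y$ was drawn last. Then $Y$ is intact and not special, and it separates the ends of this crossbar. Some other edge of $C$ has its ends on different sides of $Y$. As before, it is a crossbar at a corner $y$ of a box $B$ met by $Y$. No corner of $B$ was marked before $Y$ was drawn, so the choice of $Y$ implies that this crossbar is directed. Thus $y$ is private or was marked after $Y$ was drawn, and the corner $y'$ following $y$ is private with door $y^+y'$.

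Suppose $y^-$ is on the left of $Y$. Since $Y$ is intact, $y$ was opened before $Y$ was drawn, and so it was private at that time. Then $Y$ does not pass through $y$, and cannot separate $y^-$ from $y^+$.

Hence $y^+$ is on the left of $Y$, and $y'$ was already private when $Y$ was drawn. At that time $Y$ entered $B$ at the corner between $y^-$ and $y^+$. This corner was not a link, because links are not private and are never opened. So it was an entry followed by a private corner, and $Y$ is special by~(M4). This contradiction completes the proof of Theorem~\ref{thm:fragment}. \qed

\subsection{Proof of Theorem~\ref{thm:main}} \label{sec:main}

Let $G$ be a 3-connected graph embedded in the sphere, and let $Q$ be its vertex--face incidence graph. It is well known that $Q$ is a simple graph of minimum degree at least three whose faces are bounded by 4-cycles and in which every 4-cycle bounds a face (see~\cite{FPS}). In particular, no two vertices of $Q$ have three common neighbours. The faces of $Q$ correspond to the edges $e$ of $G$, and the diagonals of such a face are $e$ and its dual $e^*$.

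Delete an edge of $Q$ and take the union of its two faces $f_1,f_2$ as the outer face. Call the resulting graph $H$. Its outer cycle has length six, and it has $|E(G)|-2\ge4$ faces. A chord would split $H$ into two faces, so $H$ is a patch. We give it a token system that makes it a fragment with three open corners.

Direct the outer cycle. Since there is no chord and no two vertices have three common neighbours, the outer vertices of a face, if there are any, form a subpath of the outer cycle. Let the last vertex of this path be the apex of the face. Each outer vertex then has exactly one token, in the face on its outgoing edge.

For the other faces we want to choose apices so that each internal vertex $v$ is chosen at most $\deg_Q(v)-3$ times. This suffices. If $H$ has $n$ internal vertices, it has $n+2$ faces, so these vertices receive $3n$ tokens in total, and each receives at least three. By Hall's theorem, we need only show that
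\begin{equation} \label{eq:hall}
\sum_{v\in U}(\deg_Q(v)-3)\ \ge\ p
\end{equation}
whenever $U$ is a set of internal vertices such that $Q[U]$ is connected and contains $p\ge1$ faces of $Q$.

Let $Q[U]$ have $r\ge1$ further faces, whose boundary walks have total length $\ell$, and let $o$ edges leave $U$. From $2|E(Q[U])|=4p+\ell$ and Euler's formula we get
\[
\sum_{v\in U}(\deg_Q(v)-3)-p\ =\ o-\frac{\ell}{2}+3r-6 .
\]
The leaving edges cut these boundary walks into $o$ segments. Each segment lies on a face of $Q$ having a vertex outside $U$, so its length $j$ is at most two, and it contributes $2-j$ to $2o-\ell$. Let $W$ be the component of $Q-U$ containing the outer cycle of $H$. The boundary of the face of $W$ containing $U$ includes a cycle separating $U$ from $f_1$ and $f_2$. This cycle does not bound a face of $Q$, so it has at least six edges. Each of them lies on a face of $Q$ that has one or two edges in $W$ and its remaining vertices in $U$. The segment on such a face contributes one or two, respectively. Hence $2o-\ell\ge6$, and~\eqref{eq:hall} follows.

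Apply Theorem~\ref{thm:fragment} to $H$, and regard $f_1$ and $f_2$ as free. An outer vertex has load at most one in $H$ and lies on at most two further faces. So every vertex of $Q$ has load at most three.

Let $A$ be the set of edges $e$ of $G$ for which $e$ is selected, and let $B$ be the set of those for which $e^*$ is selected. These sets are disjoint, $A$ is a forest in $G$, and the duals of the edges in $B$ form a forest in $G^*$. By the duality of cuts and cycles, $G-B$ is connected. Hence $A$ extends to a spanning tree $T$ of $G-B$. Every edge of $T$ or of its co-tree is a selected diagonal or a diagonal of a free face. The degrees in both trees are therefore bounded by the loads, and this completes the proof of Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{Barnette}
D.~Barnette.
Trees in polyhedral graphs.
\emph{Canad. J. Math.}, 18:731--736, 1966.

\bibitem{Biedl}
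T.~Biedl.
Trees and co-trees with bounded degrees in planar 3-connected graphs.
In \emph{Algorithm Theory -- SWAT 2014}. Springer, 2014. arXiv:1312.4101.

\bibitem{Felsner}
S.~Felsner.
Lattice structures from planar graphs.
\emph{Electron. J. Combin.}, 11:R15, 2004.

\bibitem{FPS}
\'E.~Fusy, D.~Poulalhon, and G.~Schaeffer.
Dissections, orientations, and trees with applications to optimal mesh encoding and random sampling.
\emph{ACM Trans. Algorithms}, 4(2), 2008. arXiv:0810.2608.

\bibitem{GR}
Z.~Gao and R.~B. Richter.
2-walks in circuit graphs.
\emph{J. Combin. Theory Ser. B}, 62:259--267, 1994.

\bibitem{Grunbaum}
B.~Gr\"unbaum.
Polytopes, graphs, and complexes.
\emph{Bull. Amer. Math. Soc.}, 76:1131--1201, 1970.

\bibitem{Lo}
O.-H.~S. Lo.
On the spanning structure hierarchy of 3-connected planar graphs.
arXiv:2107.13789, 2021.

\bibitem{Ortlieb2}
C.~Ortlieb.
Toward Gr\"unbaum's conjecture bounding vertices of degree 4.
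\emph{CEUR Workshop Proceedings}, volume 3811, 2024.

\bibitem{Ortlieb1}
C.~Ortlieb.
Toward Gr\"unbaum's conjecture for 4-connected graphs.
In \emph{MFCS 2024}, volume 306 of \emph{LIPIcs}, article 77, 2024.

\bibitem{OS}
C.~Ortlieb and J.~M. Schmidt.
Toward Gr\"unbaum's conjecture.
In \emph{SWAT 2024}, volume 294 of \emph{LIPIcs}, pages 37:1--37:17, 2024. arXiv:2402.05681.

\bibitem{Spacapan}
S.~\v{S}pacapan.
A counterexample to prism-hamiltonicity of 3-connected planar graphs.
\emph{J. Combin. Theory Ser. B}, 146:364--371, 2021.

\bibitem{Tutte}
W.~T. Tutte.
A theorem on planar graphs.
\emph{Trans. Amer. Math. Soc.}, 82:99--116, 1956.

\end{thebibliography}
\end{document}
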